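# Last passage percolation with nearly exponential weights converges to the directed landscape

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that planar last passage percolation with i.i.d. weights converges to the directed landscape whenever the weight law has an exponential moment and is close enough to the exponential law. The law stays fixed as the system grows, and no solvability is assumed. In particular, passage times have GUE Tracy–Widom fluctuations and variance of order $n^{2/3}$. This follows from a stability theorem: a model that is close to the directed landscape at one scale converges to it. The proof is a Lindeberg exchange of time blocks, iterated over scales.

## 1 Introduction

A central conjecture about the Kardar–Parisi–Zhang (KPZ) class says that the scaling limit of planar last passage percolation (LPP) does not depend on the weight law, under mild assumptions. The limit itself is well understood. For exponential and geometric weights, Johansson [Joh00] found Tracy–Widom fluctuations. The KPZ fixed point and the directed landscape were constructed in [MQR21] and [DOV22], and [DV21] proved landscape convergence for the solvable LPP models.

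Much less is known without solvability. There are limit theorems in thin rectangles [BS05, BM05], under weak asymmetry or intermediate disorder [HQ18, AKQ14, KQ18, Ran24], and for vanishing perturbations of TASEP [QS23, DZ24]. In each of these, the model or the geometry degenerates as the system grows. To our knowledge, for a fixed direction and a fixed non-solvable weight law, even the exponent $1/3$ has not been established.

We prove the conjecture for a neighborhood of the exponential law. The neighborhood contains finitely supported laws, as well as gamma and Weibull laws with shape parameter near $1$.

Our starting point is the exchange argument with which Dauvergne and Zhang characterize the directed landscape in full-space and half-space [DZ24, DZ26]. They swap short time blocks one at a time, test against Brownian data at both ends, and control branching with the stationary horizon. Their two processes have identical KPZ fixed point marginals. Here the marginals agree only approximately, and we show that the exchange reduces the disagreement.

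We use several other known ideas. The representation in Section 2 is that of Sarkar and Virág [SV21], studied quantitatively in [TS25]. Tail bounds are improved by Hoffmann-Jørgensen's stopping argument and by disjoint routes, as in [GH23]. An induction over scales was applied to a line defect in [SSZ21]. The view of the KPZ fixed point as a renormalization fixed point is from [CQR15].

### 1.1 Main results

Put i.i.d. nonnegative weights on $\mathbb Z^2$, and let $G(u;v)$ be the largest weight of an up-right path from $u$ to $v$. For real $x,y$ and integers $s<t$, set
$$G(x,s;y,t)=G\big((\lfloor x\rfloor+s,s+1);(\lfloor y\rfloor+t,t)\big).$$
This function satisfies the metric composition law exactly. Write $\mathcal L$ for the directed landscape.

**Theorem 1.1.** *For every $A>1$ there is $\varepsilon>0$ with the following property. Suppose that the weights satisfy $\mathbb Ee^{\omega/A}\le A$, and that their law is within Lévy distance $\varepsilon$ of $\mathrm{Exp}(1)$. Then there are $\sigma,\tau>0$ and $a,b\in\mathbb R$ such that*
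$$\frac{G(\tau n^{2/3}x,\lfloor ns\rfloor;\tau n^{2/3}y,\lfloor nt\rfloor)-bn(t-s)-an^{2/3}(y-x)}{\sigma n^{1/3}}\ \Longrightarrow\ \mathcal L(x,s;y,t)$$
*in the uniform-on-compact topology. Moreover, for large $n$,*
$$\sup_z\Big|\mathbb P\big(G((1,1);(n,n))\le bn+z\sigma n^{1/3}\big)-F_{\rm GUE}(z)\Big|\le n^{-1/400},$$
*and $n^{-2/3}\operatorname{Var}G((1,1);(n,n))$ has a positive limit.*

The exponential law only supplies a starting scale. A **rescaled model** is a function
$$T(x,s;y,t)=\sigma^{-1}G(px,qs;py,qt)-a(y-x)-b(t-s),\qquad s<t\in\mathbb Z,$$
with any weight law, $p\ge1$, $q\in\mathbb N$ and $\sigma>0$. Let $\mathrm{wt}(\pi)$ be the weight of a path, normalized in the same way. Let $\mathrm{osc}(\pi)$ be the oscillation of $(i-j)/p$ over its vertices $(i,j)$. Let $U\ge0$ be the least number such that, for all $x\in[0,1]$,
$$\mathrm{wt}(\pi)\le U-\mathrm{osc}(\pi)\ \text{ for all $\pi$ from $(x,0)$ to time $1$},\qquad T(x,0;y,1)\ge-U\ \text{ if }|x-y|\le2.\tag{1.1}$$

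**Theorem 1.2.** *Let $T_k$ be rescaled models with $\mathbb Ee^{U/A}\le A$ for a common $A$. Suppose that $T_k\Rightarrow\mathcal L$ at integer times, uniformly on compact sets. Then for every sufficiently large $k$, the weight law of $T_k$ satisfies the conclusions of Theorem 1.1.*

**Remark 1.3.** We give no explicit value of $\varepsilon$. Universality for weight laws far from solvable ones remains open.

### 1.2 The contraction mechanism

Cut a time interval into $M$ blocks, each at distance $\eta$ in law from a landscape block. Summing the errors naively gives $M^{2/3}\eta$ in the units of the long interval. So cancellation is needed.

Consider the event that a passage time is at most $0$. If $h$ and $g$ are the profiles on the two sides of a block, then changing the block matters only where the gap $-(h+g)$ nearly closes. To the left and right of such a place, the gap is a Brownian motion killed at $0$. Its transition density is *odd* in the starting point.

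Let $z_\pm$ be the gaps at the two ends of the affected region, and let $v$ be the increment of $h-g$ across it. A monomial of degree $j$ in $(z_-,z_+,v)$ contributes about $M^{(4-j)/3}\eta$. By oddness, the only monomials of degree at most four are
$$z_-z_+,\qquad z_-z_+v,\qquad z_-z_+v^2,\qquad z_-^3z_+,\qquad z_-z_+^3.$$
The difference of the last two is a spatial derivative, and it sums to zero. Four coefficients remain. We cancel them by adjusting the four constants in Theorem 1.1. The remainder has order $M^{-1/3}\eta$.

### Organization of the paper

Section 2 proves smoothing properties of the landscape. Section 3 sets up the induction and derives tail bounds from it. Section 4 contains the exchange estimates, and Section 5 proves the contraction. Section 6 proves the theorems, and Section 7 lists open problems.

### Notation and conventions

We write $X_{s,t}=X(\cdot,s;\cdot,t)$, $X_t=X_{0,t}$, and $\diamond$ for metric composition. Thus $f\diamond X_t\diamond g=\sup_{x,y}\big(f(x)+X_t(x,y)+g(y)\big)$. Data $f,g$ are bounded above and may take the value $-\infty$. The restriction $f|_I$ equals $-\infty$ off $I$.

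In **units of $r$**, time, space and height are divided by $r$, $r^{2/3}$ and $r^{1/3}$. A function is **$(K,r)$-regular** if $|f(x)-f(y)|\le K+|x-y|$ in these units. Brownian motions have diffusivity $2$ unless stated otherwise. Dyadic means a power of two. The constants $C,c>0$ may change from line to line, and $K$ is always large.

## 2 Smoothing properties of the directed landscape

In this section we show that, up to a small error, $f\diamond\mathcal L_1$ depends smoothly on finitely many functionals of $f$.

### 2.1 Known results

**(F1)** [DOV22, Section 10] The landscape has independent increments and the usual scaling, translation and reflection symmetries. It satisfies the quadrangle inequality, and $\mathcal L(0,0;0,1)$ has law $F_{\rm GUE}$. The process $\mathcal L+(x-y)^2/(t-s)$ has sub-Gaussian spatial increments, with variance proportional to distance. Up to logarithmic factors, it is bounded by $(t-s)^{1/3}$ times a variable with tail $Ce^{-cu^{3/2}}$.

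**(F2)** If the sets $I_j\subset[-\Lambda,\Lambda]$ are at mutual distance at least $K^3$, then the arrays $\{\mathcal L_1(x,y):y\in I_j,\ |x-y|\le10K\}$ are independent up to total variation error $C\Lambda e^{-K}$. This is inherited from exponential LPP, where the corresponding geodesics stay in disjoint strips. See [Dau23, Proposition 2.6].

**(F3)** If $B$ is a Brownian motion, then $B_s=B\diamond\mathcal L_s$ is stationary modulo constants [MQR21]. The reversed process $(-B_{t-s})_{s\le t}$ has the same law as $(B_s)_{s\le t}$, modulo one constant. This is the limit of the Burke property; see [Bha24]. If $Y_-,Y_+$ are independent Brownian motions with drifts $-\theta,\theta$, then the pair
$$\mathcal H_-=Y_-,\qquad \mathcal H_+(x)=Y_-(x)+\sup_{y\le x}(Y_+-Y_-)(y)$$
is jointly stationary, and $\mathcal H_+$ is Brownian with drift $\theta$ [BSS24].

**(F4)** The parabolic Airy line ensemble $\mathcal A$ has the Brownian Gibbs property [CH14]. The increments of $\mathcal A_k(x)+x^2$ are sub-Gaussian with variance $C|x-y|$, uniformly in $k$. This is a consequence of log-concavity [Wu25].

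**(F5)** Consider $N$ Brownian motions $Z_1\ge\dots\ge Z_N$, each reflected off the next. Their transition density is a determinant whose entries are derivatives or iterated integrals, of order less than $N$, of the heat kernel [War07]. If $Z_N$ is given a positive drift, then i.i.d. exponential gaps of a suitable rate are stationary, and $Z_1$ is then Brownian with that drift [OY01].

**(F6)** [DZ24, Theorem 1.1] Suppose that a random function on rational space-time pairs satisfies the reverse triangle inequality, has independent time increments, and has the same law as $\mathcal L$ from each single starting point. Then it is a directed landscape.

### 2.2 A finite-dimensional representation

Write $\mathcal A[(0,k)\to(y,1)]$ for the last passage value across the lines of $\mathcal A$.

**Lemma 2.1.** *Let $N=K^{100}$. We can couple $\mathcal L_1$, $\mathcal A$ and continuous functions $a_1\ge\dots\ge a_N$ on $[1,K]$ so that the following hold.*

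1. *Let $\mathcal G$ be generated by the $a_k$, the lines of index above $N$, and the top $N$ lines outside $(0,K+1)$. Given $\mathcal G$, the top $N$ lines are Brownian bridges conditioned to avoid each other and $\mathcal A_{N+1}$. Let $Z$ be the probability of this avoidance.*
2. *Outside an event of probability $e^{-K}$, we have $Z\ge e^{-N^C}$, the $a_k$ are bounded by $N$, the top $N+1$ lines are bounded by $N$ on $[0,K+1]$, and*
$$\mathcal L_1(x,y)=\max_{k\le N}\big(a_k(x)+\mathcal A[(0,k)\to(y,1)]\big),\qquad x,y\in[1,K].\tag{2.1}$$

*Proof.* Brownian LPP can be computed in its melon [DOV22, Proposition 4.1]. In the scaling where the melon tends to $\mathcal A$, let $a_k(x;z)$ be the passage time from the starting point $x$ to position $z$ on line $k$. By [DOV22, Lemma 5.3], for fixed $z$ this equals the height of line $k$ at $z$, minus a first passage value across the top $k$ lines of another melon over an interval of length $x$. Put $a_k=a_k(\cdot;0)$, which depends only on the melon to the left of $0$. A subsequential limit gives part 1.

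By (F4), the top $N+1$ lines of each ensemble, with the parabola removed, have Hölder-$0.45$ constants at most $N^{0.02}$ on $[-2K,2K]$. So every passage value across these lines has absolute value at most $N^{0.6}$. Counts in the Airy point process are sums of independent Bernoulli variables. Hence $\mathcal A_N(0)$ and $\mathcal A_{N+1}(0)$ lie in $[-3N^{2/3},-2N^{2/3}]$. These statements fail with probability less than $e^{-2K}$.

Suppose the optimal path from $x$ to $y$ is below line $N$ at position $0$. It reaches line $N$ at some $z\in[0,K]$, and
$$a_N(x;z)\le a_N(x;K)-\mathcal A_N(K)+\mathcal A_N(z).$$
Its weight is then at most $-2N^{2/3}+3N^{0.6}$. This contradicts the bound $\mathcal L_1\ge-2K^2$ from (F1), and proves (2.1).

It remains to bound $Z$. The two-point function of a determinantal process is at most the product of the densities. So, except with probability $e^{-2K}$, the top $N$ gaps at $0$ and at $K+1$ exceed $e^{-3K}$. Let $d$ be the distance to $\{0,K+1\}$, and let $\delta=e^{-7K}$. By (F4), we may assume that $\mathcal A_{N+1}$ stays within $N\sqrt{d+\delta}$ of its value at the nearer endpoint. With probability at least $1/2$, all the free bridges do so with $3N$ in place of $N$. Adding $10N(N+1-k)(\sqrt{d+\delta}-\sqrt\delta)$ to bridge $k$ then produces avoidance. This shift has Cameron–Martin energy at most $N^C$. ∎

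### 2.3 Consequences

A **barrier mixture** of mass $m$ is a function $f\mapsto\int\mathbf 1(\sup(f+g)\le0)\,\nu(dg)$, where $\nu$ is a signed measure of total variation at most $m$. A product of barrier mixtures is a barrier mixture, and the masses multiply.

**Proposition 2.2.** *Let $f,g$ be supported in an interval $I$ of length at most $K$.*

1. *For all $z$ and $\tau$, $\ \mathbb P(f\diamond\mathcal L_1\diamond g\in[z,z+\tau])\le K^C\tau+e^{-cK}$.*
2. *On an event of probability $1-e^{-cK}$, the law of the increments of $f\diamond\mathcal L_1$ on $I$ is at most $e^{K^C}$ times Wiener measure.*
3. *Take at most $K$ such intervals $I_j$ and independent landscapes $\mathcal L^j$. Let $\Phi$ be a function, bounded by $1$, of the profiles $f|_{I_j}\diamond\mathcal L^j_1$ on $I_j$. There is a barrier mixture $\Psi$ of mass $e^{K^C}$, with $|\Psi|\le1$, such that $|\mathbb E\Phi-\Psi(f)|\le e^{-cK}$ for every $f$ with all $|\sup_{I_j}f|\le e^K$.*

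*Proof.* We may take $I=[1,K]$ and replace $\mathcal L_1$ by the right side of (2.1). Put $\xi_k=\sup(f+a_k)$. Then $h=f\diamond\mathcal L_1$ is the top path of the reflected system started from $\xi$ and driven by the top $N$ lines.

**Part 1.** Add the same function $\phi\ge0$, vanishing at $0$ and $K+1$, to all the top $N$ lines. This preserves avoidance and replaces $h$ by $h+\phi$. For any event $E$, the Cameron–Martin formula gives
$$\mathbb P(E+\phi)\ge\mathbb E\Big[\exp\Big(-\tfrac12\sum_{k\le N}\int\phi'\,d\mathcal A_k-\tfrac N4\int\phi'^2\Big);E\Big].\tag{2.2}$$
Use trapezoids equal to $2j\tau\le N^{-3}$ on $I$. On the event in Lemma 2.1, the exponential is at least $1/2$. The shifted events are disjoint for different integers $j$, which proves part 1.

**Part 2.** Given a good $\mathcal G$, the driving lines on $[0,K]$ have density at most $e^{N^C}$ with respect to independent Brownian motions. For Brownian drivers, (F5) bounds the density of the reflected system at position $1$ by $e^{N^C}$ within distance $CN^2$ of $\sup f$. On that set the stationary gaps have density at least $e^{-N^C}$. By the Markov property we may compare with the stationary system, whose top path is Brownian. On the event in Lemma 2.1, the two changes of drift cost a further factor $e^{N^C}$.

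**Part 3.** We treat one interval; for several, concatenate the vectors $\xi$. Let $\epsilon=e^{-N^{C'}}$ with $C'$ large. Replace the increments of the lines on $[0,\epsilon]$ by fresh Brownian increments. Keep those on $[\epsilon,K]$, and restore the endpoints linearly on $[K,K+1]$.

For free bridges this changes the law by at most $N^C\sqrt\epsilon$. It moves the lines by at most $\epsilon^{1/3}$, except with probability $\epsilon$. Avoidance can then change only if the minimum of some gap is within $2\epsilon^{1/3}$ of zero. Within $\epsilon^{1/4}$ of the endpoints, the gaps exceed $e^{-4K}$, except with probability $\epsilon$. Elsewhere, a trapezoidal Cameron–Martin shift bounds the probability by $\epsilon^c$. Dividing by $Z$, we see that the replacement changes the true law by at most $e^{-2K}$.

After the replacement, condition on $\mathcal G$ and the increments on $[\epsilon,K]$. The mean of $\Phi$ is
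$$\psi(\xi)=\int p_\epsilon(\xi,z)\tilde\Phi(z)\,dz,$$
where $p_\epsilon$ is the density in (F5), and $|\tilde\Phi|\le1$ does not depend on $f$. Restrict $z$ to $|z|\le e^{3K}$, and cut off $\xi$ smoothly at $e^{2K}$. The determinant formula extends $\psi$ to $\mathbb R^N$, with $\|\partial_1\cdots\partial_N\psi\|_1\le e^{K^C}$. Finally,
$$\psi(\xi)=(-1)^N\int\mathbf 1(\xi\le u)\,\partial_1\cdots\partial_N\psi(u)\,du,\qquad \{\xi\le u\}=\{f+\max_k(a_k-u_k)\le0\}.$$
Averaging gives $\Psi$. ∎

**Proposition 2.3.** *There is a constant $C_0$ such that the following holds. Let $V\ge K\ge\log^2\Lambda$ and $r\le s/V^{C_0}$. Let $f$ be $(V,s)$-regular on an interval $I$ with $s^{2/3}\le|I|\le\Lambda r^{2/3}$, let $g$ be supported in $I$, and put $h=f|_I\diamond\mathcal L_s$. With probability $1-e^{-cK}$, the function $h$ is $(K,r)$-regular on $I$, and the set*
$$\{x:h(x)+g(x)\ge\sup(h+g)-K^2r^{1/3}\}$$
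*is covered by $K^{C_0}$ intervals of length $r^{2/3}$.*

*Proof.* By (F1), the maximizer defining $h(y)$ is within $CVs^{2/3}$ of $y$. By the quadrangle inequality, the local increments of $h$ lie between those of two narrow wedge profiles. These have slope at most $CVs^{-1/3}$ and sub-Gaussian increments. A union bound gives regularity.

The same argument gives $(K,s')$-regularity at time $s-s'$, where $s'=rK^C$. So, in units of $s'$, we may assume that $f$ is $(K,1)$-regular, that $h=f\diamond\mathcal L_1$, and that the tolerance is a large negative power $\tau$ of $K$.

Cut $I$ into intervals of length $K^3$ and keep every second one. By (F2), we may treat the profiles on them as independent. Represent each by Lemma 2.1, with $2K^3$ in place of $K$. Cut these intervals into cells of length $\ell\asymp\tau^2N^8$, keep every third cell, and restrict $g$ to the kept cells. It suffices to treat each of the six choices.

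For a set $S$ of $K$ kept cells, let $E_S$ be the event that $h+g$ comes within $\tau$ of its supremum on every cell of $S$, and that all line increments over cells are at most $N\sqrt\ell$. The last condition fails with probability at most $e^{-K}$, by (F4).

Let $\phi_S$ equal $3\tau$ on $S$ and fall linearly to zero across the adjacent cells. By (2.2), $\mathbb P(E_S+\phi_S)\ge\mathbb P(E_S)/2$. On $E_S+\phi_S$, the $K$ highest cells are exactly those of $S$. These events are therefore disjoint, and $\sum_S\mathbb P(E_S)\le2$. So the probability of $2K$ nearly maximal cells is at most $2\binom{2K}{K}^{-1}+e^{-cK}$. ∎

## 3 The induction and moderate deviation bounds

### 3.1 The induction hypothesis

Let $p^X_m(f,g)=\mathbb P(f\diamond X_m\diamond g\le0)$, and define
$$\|X-X'\|_{m,w}=m^{-1/3}\sup_{f,g}\int\big|p^X_m-p^{X'}_m\big|(f+\zeta,g)\,d\zeta.$$
The supremum is over data supported in a common interval of length $wm^{2/3}$. The integral is the $L^1$-Wasserstein distance between the two passage times. Fix a large constant $C_1$, and put
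$$\gamma=1/100,\qquad W_m=(\log m)^{C_1},\qquad\|\cdot\|_m=\|\cdot\|_{m,W_m}.$$
For $P=(\alpha,\beta,a,b)$ let
$$\mathcal L^P(x,s;y,t)=\alpha\mathcal L(e^\beta x,s;e^\beta y,t)+a(y-x)+b(t-s),$$
and let $|P|_m=|\alpha|+|\beta|+m^{1/3}|a|+m^{2/3}|b|$. The pair $(\alpha,\beta)$ will always be near $(1,0)$.

**Lemma 3.1.** *For $r\le m$ and $w\ge2$,*
$$|P-Q|_m\le C\|\mathcal L^P-\mathcal L^Q\|_{m,w},\qquad\|\mathcal L^P-\mathcal L^Q\|_{r,w}\le Cw^2\|\mathcal L^P-\mathcal L^Q\|_{m,w}.$$
*The second bound also holds if, on its left side, $Q$ is replaced by the point $Q'$ that has the $\beta$-coordinate of $Q$ and the other coordinates of $P$.*

*Proof.* Use narrow wedges at displacements $0$ and $\pm m^{2/3}$. The mean absolute deviation determines $\alpha$, and the three means then determine $\beta,a,b$. This gives the first bound.

The obvious coupling gives $\|\mathcal L^Q-\mathcal L^{Q'}\|_{r,w}\le Cw^2|Q-Q'|_m$ for all $r\le m$. By scaling, $\|\mathcal L^P-\mathcal L^{Q'}\|_{r,w}$ does not depend on $r$. The remaining claims follow from the triangle inequality. ∎

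Fix a large dyadic $m_0$, depending only on $A$, and let $T=T_k$. For dyadic $n\ge m_0^{100}$, our hypothesis is the following.

**(H$_n$)** There are $P_m$ for dyadic $m\in[m_0,n]$, with $P_m=(1,0,0,0)$ for $m\le m_0^{100}$, such that
$$\|T-\mathcal L^{P_m}\|_m\le m^{-\gamma}\quad(m\le n),\qquad\|\mathcal L^{P_{2m}}-\mathcal L^{P_m}\|_m\le2m^{-\gamma}\quad(m<n).$$

For large $k$ this holds at $n=m_0^{100}$, by Skorokhod coupling and the uniform integrability given by (1.1). We may also assume that, with probability $0.9$, $|T-\mathcal L|\le1$ whenever all four coordinates are at most $m_0^3$ in absolute value.

Until Section 6, we assume (H$_n$). Lemma 3.1 gives
$$\|T-\mathcal L^{P_n}\|_m\le W_m^3m^{-\gamma},\qquad m_0\le m\le n.\tag{3.1}$$
Subtract a linear function, and change the units of space and height by factors near $1$, so that **$\mathcal L^{P_n}$ becomes $\mathcal L$**. The bounds (1.1) persist up to constants. Set
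$$R=(\log n)^{20},\qquad w=R^{C_0+4},\qquad W=W_n,\qquad M=2^{\lfloor(\log n)^\kappa\rfloor}.$$
Here $C_1$ is large enough that $W\ge w^{10}$, and $\kappa>0$ is a small constant chosen in Lemma 4.4. Every power of $W$ is $M^{o(1)}$, and $M=n^{o(1)}$.

A quantity is **negligible** if it is smaller than every power of $1/n$. An event holds **with overwhelming probability** (w.o.p.) if its complement has negligible probability. By (1.1), the passage times below have moments polynomial in $n$, once the suprema of the data are subtracted. So such complements contribute negligibly to expectations. Also by (1.1), we may ignore paths that travel farther than $n^3$.

### 3.2 Shape and continuity

An **admissible model** is either $T$, or $\mathcal L^P$ with $|P-P_n|_n\le n^{-\gamma/2}$. A **hybrid** is a composition of at most ten independent pieces of admissible models.

**Proposition 3.2.** *Let $X$ be a hybrid. W.o.p., for all $u\in[n^{1/2},2n]$, all integers $s<t$ in $[0,2n]$ with $t-s\le u$, all $|x|\le n$, all $y$, and all $|v|\le W^2u^{-1/3}$,*
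$$X(x,s;y,t)\le\tfrac12Ru^{1/3}+(1+o(1))v^2(t-s)-2v(y-x),\tag{3.2}$$
$$X(x,s;x+v(t-s),t)\ge-\tfrac12Ru^{1/3}-(1+o(1))v^2(t-s).\tag{3.3}$$
*Moreover, in units of any $r\in[n^{1/2},n]$, each admissible model satisfies (F2) with $K=R$, $\Lambda\le n$ and negligible error.*

*Proof.* The two bounds add over pieces and hold for $\mathcal L^P$ by (F1). So we consider $T$.

**Step 1: the upper tail.** We claim that for dyadic $m\in[m_0,n]$ and fixed $|v|\le m^{-1/3}\log^{30}m$, with probability $1-e^{-\log^2m}$,
$$T(x,s;y,t)-v^2(t-s)+2v(y-x)\le m^{1/3}\log^5m\tag{3.4}$$
for all $x\in[0,m]$, all $y$, and all $0\le s<t\le m$. We use induction on $m$.

First allow $|v|$ to be twice as large. Consider only paths that lie, at integer times, in a fixed interval of length $4D$, where $D=m^{2/3}\log^{31}m$. For a time interval $J$, let $Y(J)\ge0$ be the largest tilted weight, as on the left of (3.4), of such a path within $J$. Then
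$$\mathbb P\big(Y([0,m])>m^{1/3}\log^2m\big)\le1/2.\tag{3.5}$$
For $m\le m_0^2$, this follows from the initial coupling and (F1).

For larger $m$, take a dyadic $r\asymp m/\log^{15}m$. Every time interval consists of two end pieces shorter than $r$ and $O(\log\log m)$ dyadic intervals of length at least $r$. By induction, the end pieces contribute $O(m^{1/3})$. By (3.1) with linear data and (F1), a dyadic interval contributes more than $m^{1/3}\log m$ with probability at most $m^{-c}$. There are polylogarithmically many of these intervals, which proves (3.5).

The function $Y$ is subadditive, and its values on disjoint intervals are independent. Restart it whenever it exceeds $m^{1/3}\log^2m$. By (3.5), there are at least $j$ restarts with probability at most $2^{-j}$. By (1.1), each overshoot is at most $C\log^2m$, except with probability $e^{-3\log^2m}$. Hence $Y([0,m])\le\frac12m^{1/3}\log^5m$, except with probability $e^{-2\log^2m}$. Take a union bound over spatial intervals.

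Now cut an unrestricted path each time it has moved distance $D$. For a completed piece, apply the last bound with tilt $\pm2m^{-1/3}\log^{30}m$, and use (1.1) for its final step. Its weight with the original tilt $v$ is then negative. Only the last piece contributes, which proves (3.4).

**Step 2: the lower tail.** Let $m\ge n^{1/10}$ be dyadic and $|v|\le m^{-1/3}\log^{25}m$. We construct $\lceil\log^2m\rceil$ routes from $(x,0)$ to $(x+vm,m)$.

Let $d(t)=\min(t,m-t)$. Route $i$ visits $x+vt+i\,d(t)^{2/3}\log^6m$ at each time when $d(t)$ is dyadic and at least $m^{1/10}$. By (3.1), a leg of duration $\ell$ and displacement $\Delta$ has weight at least $-\Delta^2/\ell-\ell^{1/3}\log m$, with probability $1-m^{-c}$. Apply (3.4) with the tilts $\Delta/\ell\pm\ell^{-1/3}$, together with (1.1). This shows that the geodesic of the leg stays within $C\ell^{2/3}\log^5m$ of the straight line.

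These corridors are disjoint for different routes. So the routes succeed independently, each with probability at least $1/2$. The two short ends cost at most $Cm^{1/10}\log^2m$, by (1.1). Hence w.o.p.
$$T(x,0;x+vm,m)\ge-v^2m-m^{1/3}\log^{17}m.\tag{3.6}$$
Using (1.1) on the first and last steps makes this uniform in the endpoints.

**Step 3: assembly.** Let $m$ be the largest dyadic number with $m\le\min(u,n)$ and $|v|m^{1/3}\le\log^{24}n$. Cut $[s,t]$ into intervals of length $m$, and shorter ones of distinct dyadic lengths. Apply (3.4) and (3.6), or (1.1) for lengths below $n^{1/10}$. The total error is $O(u^{1/3}\log^{17}n)+o(v^2(t-s))$. A fine grid of tilts gives uniformity in $v$.

Finally, work in units of $r$. By (3.2), (3.3) and (1.1), a geodesic with displacement at most $10R$ has oscillation $O(R^2)$. So the arrays in (F2) are w.o.p. determined by disjoint sets of weights. ∎

In units of $r\ge n^{1/2}$, we obtain w.o.p.
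$$X_r(x,y)\le R-2|x-y|,\qquad X_r(x,x)\ge-R.\tag{3.7}$$

A **test** on $[0,n']$ is a pair of data supported in an interval of length $O(W)n'^{2/3}$. By Proposition 3.2, w.o.p. all paths of nearly optimal weight stay well inside a larger interval of this form, which we call the **window**. We restrict intermediate profiles to the window without further comment.

**Lemma 3.3.** *Let $X$ be a hybrid and $(f,g)$ a test on $[0,n']$, where $n^{0.99}\le n'\le2n$. W.o.p., for all $t\ge n'/4$ and $u\in[n^{1/2},n']$, the profile $f\diamond X_t$ is $(W^6,u)$-regular on the window. The time-reversed statement also holds.*

*Proof.* Take a geodesic on $[0,t]$ between points of the window. Let its displacement be $D$ over the last $2u$ time units, and $D/2+e$ over the last $u$. Apply (3.2) to the two halves and (3.3) to their union. This gives
$$|e|\le o(1)|D|+C\sqrt R\,u^{2/3}.$$
So the normalized displacements $\Delta_u$ satisfy $\Delta_u\le0.9\Delta_{2u}+C\sqrt R$, and hence $\Delta_u=O(W)$ at every scale.

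To move the endpoint by at most $u^{2/3}$, reroute the last $u$ time units. By Proposition 3.2 this costs $O(W^2)u^{1/3}$. For distances above $t^{2/3}$, use that proposition directly. Thus the profile changes by at most $W^3\sqrt d$ over any distance $d\ge n^{1/3}$, which implies the claim. ∎

## 4 The exchange estimates

In Sections 4 and 5, we fix $\eta\in[n^{-\gamma},n^{-\gamma/2}]$. The letters $X,X'$ denote admissible models that satisfy
$$\|X-\mathcal L\|_{r,w}\le\eta_r:=\eta\,(n/r)^\gamma\qquad\text{for all dyadic }r\in[n^{0.8},n].\tag{4.1}$$
We first bound the cost of a swap up to a power of $W$. We then show that the effects of different swaps add.

### 4.1 Clusters

Work in units of a dyadic $r\in[n^{0.8},n]$. Divide $\mathbb R$ into **cells** of length $R^3$, rounded so that shifts by one cell preserve the law of $T$. A cell is **active** for $(f,g)$ if $\sup(f+g)>-10R$ on it. An interval $D$ of consecutive cells is a **cluster** if:

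- $|D|\le w$ and $\sup_D(f+g)\le R$;
- its first five and last five cells, the **margins**, are inactive;
- the remaining cells begin and end with an active cell, and contain no five consecutive inactive cells.

This depends only on the data in $D$. Put
$$k_D^X(f,g)=\mathbf 1(D\text{ is a cluster})\,\big(p_r^X-p_r^{\mathcal L}\big)(f|_D,g|_D).$$
Call $(f,g)$ **good** if $f$ is $(R,r)$-regular, and the points where $f+g$ is within $R^2$ of its supremum are covered by $R^{C_0}$ unit intervals.

**Lemma 4.1.** *Let $(f,g)$ be good. Up to negligible errors, $p^X_r(f,g)=0$ if $\sup(f+g)>R$, and otherwise*
$$p^X_r(f,g)=\prod_{\text{clusters }D}p^X_r(f|_D,g|_D).\tag{4.2}$$
*Consequently, $\int|p^X_r-p_r^{\mathcal L}|(f+\zeta,g)\,d\zeta\le W\eta_r$.*

*Proof.* The first claim follows from (3.7). Suppose $\sup(f+g)\le R$. Then at most $2R^{C_0}$ cells are active, so each lies in exactly one cluster.

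If $f(x)+X_r(x,y)+g(y)>0$, then (3.7) and regularity show that $y$ lies in an active cell and that $|x-y|\le3R$. The independence statement in Proposition 3.2 now gives (4.2).

As $\zeta$ varies subject to $\sup(f+\zeta+g)\le R$, at most $4R^{2C_0}$ intervals occur as clusters. Each contributes at most $\eta_r$ to the integral. ∎

### 4.2 Swapping a time interval

**Lemma 4.2.** *Let $F,F'$ be the passage times of a test on $[0,n']$, $n'\le2n$, in two hybrids with at most five pieces. Suppose they agree outside an interval $S$ of length $s\ge n^{0.99}$, on which they use $X$ and $\mathcal L$ respectively. For every $1$-Lipschitz function $\varphi$, which may depend on the noise outside $S$,*
$$|\mathbb E\varphi(F)-\mathbb E\varphi(F')|\le W^C\eta_ss^{1/3}.$$

*Proof.* Split $S$ at $n'/2$. By symmetry it suffices to treat the later part. We replace $X$ by $\mathcal L$ there in order of increasing time. The incoming profile $f$ is always covered by Lemma 3.3.

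First replace an initial piece of length about $n^{0.9}$. By regularity and (3.2)–(3.3), both passage times are within $W^Cn^{0.3}$ of $\sup(f+g)$, where $g$ is the outgoing profile. This error is acceptable, since $\eta_ss^{1/3}\ge n^{0.32}$.

Suppose that a stretch of length $u$ has been replaced. Next replace a block of dyadic length $r\in[n^{0.8},u/W^{6C_0}]$. Condition on the noise outside the stretch and the block. By Proposition 2.3 with $K=R$, the profiles on the two sides of the block are good w.o.p. So Lemma 4.1 bounds the cost by $2W\eta_rr^{1/3}$.

Choose the initial piece so that the remaining length is a multiple of a dyadic number near $n^{0.85}$. Taking each $r$ as large as possible then uses at most $W^C$ blocks. ∎

Combine this with Proposition 2.2(1), taking $K=W^2$. For every test on $[0,n']$, and every such hybrid $Y$ of $X$ and $\mathcal L$,
$$\big|p^Y_{n'}(f,g)-p^{\mathcal L}_{n'}(f,g)\big|\le W^C\sqrt{\eta_{n'}}.\tag{4.3}$$
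In the same way, (4.1) gives $|k_D^X|\le W^C\sqrt{\eta_r}$.

### 4.3 Additivity of swaps

Fix a test on $[0,n']$, with $n'\in[n/M,2n]$ dyadic, and a $1$-Lipschitz function $\varphi$. Let $E(S)$ be the mean of $\varphi$ of the passage time when $X$ is used on $S$ and $\mathcal L$ is used elsewhere.

**Lemma 4.4.** *If $\kappa$ is small, then for consecutive intervals $S_1,\dots,S_k$ with endpoints in $(n'/M)\mathbb Z$,*
$$\Big|E\Big(\bigcup_iS_i\Big)-E(\emptyset)-\sum_i\big(E(S_i)-E(\emptyset)\big)\Big|\le M^{-1}\eta\,n'^{1/3}.$$

*Proof.* The expression is a sum of at most $M$ mixed differences
$$E(S\cup S')-E(S)-E(S')+E(\emptyset),\tag{4.4}$$
where $S'$ immediately follows $S$. Remove the last $s=n'M^{-10}$ time units from $S$. By Lemma 4.2, this changes (4.4) by at most $M^{-3}\eta n'^{1/3}$. There is now a stretch of landscape between $S$ and $S'$. Reversing time if necessary, we may assume that it begins after $n'/4$.

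Cut $S'$ into blocks of length $r=s/M^2$, and switch them to $X$ from last to first. The term of (4.4) belonging to one block is
$$\mathbb EH(f')-\mathbb EH(f),\qquad H(f)=\mathbb E\varphi(f\diamond X_r\diamond g)-\mathbb E\varphi(f\diamond\mathcal L_r\diamond g).\tag{4.5}$$
Here we have conditioned on the outgoing profile $g$. The profiles $f',f$ enter the block with and without $X$ on $S$. Each has just evolved through the landscape for time at least $s$. Put $b=2W\eta_rr^{1/3}$. We show that (4.5) is at most $M^{-20}b$ in absolute value. There are at most $M^{12}$ blocks, so this suffices.

Let $f_1',f_1$ be the profiles at time $s/M$ before the block. Use units of $s/M$, and put $K=\log^3M$. Let $\lambda=\lceil\sup(f_1+g)\rceil$. Let $\Sigma$ be the set of unit intervals on which $\sup(f_1+g)>\lambda-K^2$.

By Proposition 2.3 and (F1), with probability $1-e^{-cK}$ we have the following: $|\Sigma|\le K^C$; the profile $f_1$ is $(K,s/M)$-regular; $|f-f_1|\le2K$; and $(f,g)$ is good at scale $r$. On this event, $|H(f)|\le b$. Up to a negligible error, $H(f)$ is also unchanged when both data are restricted to the unit neighborhood of $\Sigma$. Let $H_\Sigma$ be this restricted function, truncated at $\pm b$.

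For fixed $\Sigma$, apply (F2) and Proposition 2.2(3) to the components of its $K^3$-neighborhood, with a power of $K$ in place of $K$. This replaces $\mathbb E[H_\Sigma(f)\mid f_1]$ by $b\Psi_\Sigma(f_1)$, with error $be^{-cK}$. Here $\Psi_\Sigma$ is a barrier mixture of mass $e^{K^C}$. The height condition holds once the initial data have supremum $0$, since then $|f_1|\le M^C$ on the window w.o.p.

The indicator of a given value of $(\lambda,\Sigma)$ is a barrier mixture of mass at most $2^{|\Sigma|+1}$. There are at most $e^{K^C}$ relevant values. Thus
$$\mathbb EH(f)=b\,\mathbb E\Psi(f_1)+O(be^{-cK})$$
for one barrier mixture $\Psi$ of mass $e^{K^C}$. The same identity holds for $f'$ and $f_1'$, with the same $\Psi$. By (4.3), the difference is at most
$$b\big(e^{K^C}n^{-\gamma/5}+Ce^{-cK}\big).$$
Choose $\kappa$ so that $K^C\le\sqrt{\log n}$. ∎

## 5 Contraction

Let $m\asymp n/W^{C_2}$ be dyadic, where $C_2$ is a large constant chosen in Section 5.3. Let $r=m/M$. We attach four numbers to each model at scale $r$. We then show that two models with the same four numbers are very close at scale $n$.

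### 5.1 Four moments

Use units of $r$. Let $h,g$ be independent Brownian motions, and add to $h$ a constant distributed according to Lebesgue measure. Write $\mathbb Q$ for the resulting measure. With an independent landscape $\mathcal L^*$, put
$$h^-(y)=-\max_{|y'-y|\le10R}\big(-h(y')+\mathcal L^*_1(y',y)\big).$$
By (F3), this is w.o.p. the stationary profile one time unit before $h$.

For a cell endpoint $x$, let $I_\ell=[x-\ell,x+\ell]$, and define the local observable
$$O_x^X=\sum_{D:\ \min D=x}k_D^X(h^-,g)\,\mathbf 1\big(h+g\le0\text{ on }I_{2w}\setminus D\big).$$
Let $z_\pm=-(h+g)(x\pm2w)$, and let $v$ be the increment of $h-g$ across $I_{2w}$. Define
$$\mu(X)=\int z_-z_+\,\big(1,\ v,\ v^2,\ z_-^2+z_+^2\big)\,O_x^X\,d\mathbb Q\ \in\ \mathbb R^4.$$
This does not depend on $x$. The cluster condition confines the additive constant. Integrating over that constant first gives
$$\int(1+|z_-|+|z_+|+|v|)^5\,\big|O_x^X-O_x^{X'}\big|\,d\mathbb Q\le W^C\|X-X'\|_{r,w}.\tag{5.1}$$
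In particular, $\mu(\mathcal L)=0$, $|\mu(X)|\le M\eta$, and $P\mapsto\mu(\mathcal L^P)$ is continuous.

**Proposition 5.1.** *If $X$ and $X'$ satisfy (4.1), then for $n'\in\{n,2n\}$,*
$$\|X-X'\|_{n',3W}\le W^{-10}\eta+M^4|\mu(X)-\mu(X')|.$$

Below we abbreviate $k_D=k_D^X-k_D^{X'}$, $O_x=O_x^X-O_x^{X'}$ and $\mu=\mu(X)-\mu(X')$.

### 5.2 Brownian data

**Lemma 5.2.** *Let $J$ be an interval of cells at scale $m$, and let $B,B'$ be independent Brownian motions. In units of $m$,*
$$\int\mathbb E\,|k_J(B+\zeta,B')|\,d\zeta\le M^{-1/4}\eta+M^2|\mu|.$$

*Proof.* Return to units of $r$, so that the time interval is $[0,M]$. Absorb $\zeta$ into $B$, and again call the measure $\mathbb Q$. Let $\Xi(B,B')$ be the sign of $k_J$. It vanishes unless $J$ is a cluster.

Fix the increments of $B$ and $B'$, and apply Lemma 4.4 to $X$ and to $X'$, with the derivative of $\varphi$ given by $\Xi$. This bounds the left side of the lemma by
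$$2M^{-1}\eta+M^{-1/3}\sum_{t=0}^{M-1}|\mathcal I_t|.\tag{5.2}$$
Here $\mathcal I_t$ is the integral of $\Xi$ against the difference of two probabilities that the passage time from $B|_J$ to $B'|_J$ is at most $0$. The two hybrids use $X$ and $X'$ respectively on $[t,t+1]$, and $\mathcal L$ elsewhere.

Put $t_*=\min(t+1,M-t)$. We will prove
$$|\mathcal I_t|\le W^C\big(\eta_r/t_*+M|\mu|\big).\tag{5.3}$$
Since $\eta_r\le W^CM^\gamma\eta$, inserting this in (5.2) proves the lemma.

**Step 1: a sum of local observables.** Put $B_s=B\diamond\mathcal L_s$, $h=B_{t+1}$ and $g=\mathcal L_{t+1,M}\diamond B'$. Let $J'$ be $J$ without its first and last cells.

Suppose $\Xi\ne0$. By Brownian regularity and (F1), w.o.p. both $B_t+g$ and $h+g$ are below $-5RM^{1/3}$ on the margins of $J$. Also, geodesics move at most $CRM^{2/3}$, which is less than one cell of $J$. So the event in question is $B_t|_{J'}\diamond X_1\diamond g|_{J'}\le0$. These data are good w.o.p., by Proposition 2.3 and stationarity. In particular, Lemma 4.1 gives (5.3) when $t_*\le W^{100}$. Assume from now on that $t_*>W^{100}$.

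Expand the product (4.2) around its value for $\mathcal L$. The terms with two or more factors $k_D^X$ contribute at most $M^C\eta_r^{3/2}\le\eta_r/M$. In the linear term for $D$, the remaining product is the conditional probability that $h+g\le0$ on $J'\setminus D$. When $\sup(B_t+g)>R$, both the original probability and these linear terms are negligible.

Let $\mathcal W_\ell$ be the event that $h+g\le0$ on $J'\setminus I_\ell$. We have shown that
$$\mathcal I_t=\sum_x\int\Xi\,O_x\,\mathbf 1_{\mathcal W_{2w}}\,d\mathbb Q+O(\eta_r/M).\tag{5.4}$$
We may let $x$ run between two points in the middles of the margins of $J$. There are at most $WM^{2/3}$ terms.

**Step 2: removing the fifth moment.** The processes $h+g$ and $h-g$ are independent Brownian motions of diffusivity $4$. Let $\mathsf p_s$ be their heat kernel, and let
$$\mathsf q_s(z,z')=\mathsf p_s(z-z')-\mathsf p_s(z+z')$$
be the kernel killed at $0$. Let $e$ be the cell length at scale $r$, and consider
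$$O'_x=\big[\mathbf 1((h+g)(x+e)\ge-1)-\mathbf 1((h+g)(x)\ge-1)\big]\,\mathbf 1(h+g\le0\text{ on }I_{2w}).$$
If $O'_x$ replaces $O_x$ in (5.4), the sum telescopes to two terms in the margins. These are negligible.

We have $\int_0^\infty\mathsf q_s(z,z')z'\,dz'=z$ and $\int_0^\infty\mathsf q_s(z,z')z'^3\,dz'=z^3+12sz$. Therefore the integrals of $O'_x$ against
$$z_-z_+,\qquad z_-z_+v,\qquad z_-z_+v^2,\qquad z_-^3z_+,\qquad z_-z_+^3\tag{5.5}$$
are $0,0,0,4e,-4e$. Add a multiple of $O'_x$ to $O_x$ so that its last two integrals become equal. By (5.1), the coefficient is $O(W^C\eta_r)$. Now all five integrals are $O(|\mu|)$, and the left side of (5.1) remains at most $W^C\eta_r$.

**Step 3: the branching estimate.** By (F3), we may recover the original data from $h$ and $g$ using independent landscapes:
$$B=-\big((-h)\diamond\mathcal L^*_{t+1}\big),\qquad B'=-\big((-g)\diamond\mathcal L^{**}_{M-t-1}\big).\tag{5.6}$$
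Fix $x$. Let $\Xi_\ell$ be the value of $\Xi$ when starting points in $I_\ell$ are excluded from both maxima in (5.6). It depends only on $\mathcal L^*$, $\mathcal L^{**}$, and the values of $h,g$ outside $I_\ell$. We use the scales $\ell=4w,8w,\dots,\ell_*$, where $\ell_*\asymp t_*^{2/3}/W^{10}$.

Prescribe the values of $h,g$ at $x\pm\ell$, with $|h+g|$ and the increments across $I_\ell$ at most $2W^3\sqrt\ell$. Continue them outward as independent Brownian motions. We claim that
$$\mathbb P(\mathcal W_\ell)\le W^C\frac{\ell}{M^{2/3}},\qquad\mathbb P(\mathcal W_\ell,\ \Xi_\ell\ne\Xi_{2\ell})\le W^C\Big(\frac\ell{\ell_*}\Big)^3\frac{\ell_*}{M^{2/3}}.\tag{5.7}$$
The first bound is the reflection principle on each side of $x$.

If $\Xi_\ell\ne\Xi_{2\ell}$, then a maximizer in one of the restricted problems lies in $I_{2\ell}$. Say this happens for $-h$, with target $y$. By (F1), w.o.p. $|y-x|\le CRt^{2/3}$.

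Run the stationary pair of (F3), with $\theta=R^2t^{-1/3}$, backward through $\mathcal L^*$, and call the result $\mathcal H_\pm$. W.o.p., their geodesics from $I_{2\ell_*}$ end on opposite sides of all these targets $y$. By the quadrangle inequality, the increments of $\mathcal L^*_{t+1}(\cdot,y)$ on $I_{2\ell_*}$ then lie between those of $\mathcal H_-$ and $\mathcal H_+$.

Measure increments outward from $x\pm2\ell$. The maximizing property and $\mathcal W_\ell$ imply, up to a tolerance $W^4\sqrt\ell$, that
$$\mathcal H_-\le h\le-g\ \text{ on }[x+2\ell,x+\ell_*],\qquad\mathcal H_+\le h\le-g\ \text{ on }[x-\ell_*,x-2\ell].$$
By the formula in (F3), the increments of $\mathcal H_-$ on the right are independent of those of $\mathcal H_+$ on the left. So these two events are independent.

Each event keeps three independent Brownian motions in order, and $\theta\sqrt{\ell_*}\le1$. The Karlin–McGregor formula bounds its probability by $W^C(\ell/\ell_*)^{3/2}$, as in the branch estimates of [DZ24, DZ26]. At $x\pm\ell_*$, w.o.p. $|h+g|\le W^4\sqrt{\ell_*}$. The remaining part of $\mathcal W_\ell$ therefore costs $W^C\ell_*/M^{2/3}$. This proves (5.7).

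The same argument applies to the event $\Xi\ne\Xi_{4w}$. The resulting necessary conditions do not involve the additive constant, over which $|O_x|$ integrates to at most $W^C\eta_r$. So replacing $\Xi$ by $\Xi_{4w}$ in one term of (5.4) costs at most
$$W^C\eta_r\,\ell_*^{-2}M^{-2/3}.\tag{5.8}$$

**Step 4: expansion of the killed kernel.** By (F1), the geodesics defining $\Xi_\ell$ move at most $10R$ in their first time unit, w.o.p. They start outside $I_{4w}$. So (F2) allows us to define $O_x$ with an independent copy of $\mathcal L^*_1$, at negligible cost.

Let $\nu$ be the image of the signed measure $O_x\,d\mathbb Q$ under $(z_-,z_+,v)$. Integrate out $h$ and $g$ inside $I_\ell$, subject to $h+g\le0$ on $I_\ell\setminus I_{2w}$. The corresponding boundary variables $(\bar z_-,\bar z_+,\bar v)$ of $I_\ell$ then have the signed density
$$\mathsf K_\ell=\int\mathsf q_s(z_-,\bar z_-)\,\mathsf q_s(z_+,\bar z_+)\,\mathsf p_{2s}(\bar v-v)\,d\nu,\qquad s=\ell-2w\ge\ell/2.$$
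Outside $I_\ell$, the paths continue as independent Brownian motions.

The integrand is odd in $z_-$ and in $z_+$. So its Taylor polynomial of degree four contains only the monomials (5.5). Its derivatives of order $j$ are $O(\ell^{-(3+j)/2})$. By Step 2,
$$|\mathsf K_\ell|\le W^C\ell^{-3/2}\big(\eta_r\ell^{-5/2}+|\mu|\big).$$
The mass of $\mathsf K_\ell$ where some boundary variable exceeds $W^3\sqrt\ell$ in absolute value is negligible. Its total variation is therefore at most $W^C(\eta_r\ell^{-5/2}+|\mu|)$.

Write
$$\Xi_{4w}=\Xi_{\ell_*}+\sum_{\ell<\ell_*}(\Xi_\ell-\Xi_{2\ell}),$$
and use $\mathsf K_\ell$ for the term of index $\ell$. By (5.7) and (5.8), one term of (5.4) is at most
$$W^C\frac{\ell_*}{M^{2/3}}\sum_{\ell\le\ell_*}\Big(\frac\ell{\ell_*}\Big)^3\big(\eta_r\ell^{-5/2}+|\mu|\big)\le\frac{W^C}{M^{2/3}}\big(\eta_r\ell_*^{-3/2}+M|\mu|\big).$$
Summing over $x$ gives (5.3). ∎

### 5.3 From Brownian to general data

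*Proof of Proposition 5.1.* Fix a test and a $1$-Lipschitz function $\varphi$. In both models, replace the first and last $s$ time units by $\mathcal L$, where $s\asymp n/W^{C_3}$ is dyadic. By Lemma 4.2, if $C_3$ is large, this costs at most $W^{-11}\eta n^{1/3}$.

Cut the rest into blocks of length $m$. By Lemma 4.4, it suffices to compare $X$ and $X'$ on one block at a time, with $\mathcal L$ elsewhere. There are at most $W^C$ blocks.

The profiles $f,g$ beside such a block are independent. Each is a landscape evolution of duration at least $s$. By (F1), at time distance $s/2$ from the block they are $(W^C,s/2)$-regular. Take $C_2$ large relative to $C_3$. Then Proposition 2.3 shows that $(f,g)$ is good at scale $m$ w.o.p. In units of $m$, Lemma 4.1 bounds the contribution of the block by
$$\sum_J\mathbb E\,\Theta_J(f,g),\qquad\Theta_J(f,g)=\int|k_J(f+\zeta,g)|\,d\zeta\le2\eta_m,$$
up to a negligible error. The sum has at most $W^C$ terms, and $\Theta_J$ depends only on the increments of $f$ and $g$ in $J$.

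Put $K=\log^3W$ and $u=mW$. By Proposition 2.3, with probability $1-e^{-cK}$, the profiles at time distance $u$ from the block are $(K,u)$-regular. In units of $u$, the interval $J$ has length at most $1$, and only data within $3K$ of $J$ matter. Proposition 2.2(2) and Lemma 5.2 give
$$\mathbb E\,\Theta_J(f,g)\le e^{K^C}\big(M^{-1/4}\eta+M^2|\mu|\big)+Ce^{-cK}\eta_m.$$
Here $e^{K^C}=M^{o(1)}$, while $e^{-cK}$ is smaller than every power of $1/W$. Summing proves the proposition. ∎

## 6 Convergence to the directed landscape

### 6.1 Matching the moments

**Proposition 6.1.** *If $m_0$ is large, then (H$_n$) implies (H$_{2n}$).*

*Proof.* Put $\rho=M^7n^{-\gamma}$. Choose $\theta>0$ so that increasing $\beta$ by $\theta$ moves $\mathcal L$ by exactly $\rho$ in $\|\cdot\|_{n,W/2}$. Such a $\theta=O(\rho)$ exists, by continuity and Lemma 3.1. Let $\mathcal B$ be the box of parameter increments with
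$$|\alpha|\le\rho,\qquad|\beta|\le\theta,\qquad n^{1/3}|a|\le\rho,\qquad n^{2/3}|b|\le\rho.$$
For $P\in\mathcal B$, let $X^P$ be the landscape with parameter $P_n+P$, and put $\mu(P)=\mu(X^P)$. By the proof of Lemma 3.1, each $X^P$ satisfies (4.1) with $\eta=W^3\rho$.

Suppose that $P,Q\in\mathcal B$ and $P-Q\in\partial\mathcal B$. Then
$$\|X^P-X^Q\|_n\ge W^{-3}\rho.$$
If a coordinate other than $\beta$ is extremal, this is the first bound of Lemma 3.1. If $\beta$ is extremal, it follows from the last assertion of that lemma and a rescaling of space. Proposition 5.1 therefore gives
$$|\mu(P)-\mu(Q)|\ge M^{-5}\rho=M^2n^{-\gamma}.\tag{6.1}$$

By (6.1), the homotopy
$$P\mapsto\mu\Big(\frac P{1+\lambda}\Big)-\mu\Big(\frac{-\lambda P}{1+\lambda}\Big),\qquad0\le\lambda\le1,$$
never vanishes on $\partial\mathcal B$. It joins $\mu$ to an odd map. By Borsuk's theorem, $\mu$ has odd degree at $0$. By (6.1) with $Q=0$, the image $\mu(\mathcal B)$ contains the open ball of radius $M^2n^{-\gamma}$.

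By (3.1), $T$ satisfies (4.1) with $\eta=W^4n^{-\gamma}$. Hence $|\mu(T)|\le MW^4n^{-\gamma}$, and there is $P\in\mathcal B$ with $\mu(P)=\mu(T)$.

Let $\Delta=\|X^P-\mathcal L\|_n$. By Lemma 3.1, both $T$ and $X^P$ satisfy (4.1) with $\eta=\min\{W^3\rho,\ W^4(n^{-\gamma}+\Delta)\}$. Proposition 5.1 gives, in the original units,
$$\|T-X^P\|_{n'}\le CW^{-6}(n^{-\gamma}+\Delta),\qquad n'\in\{n,2n\}.$$
Since $\Delta\le n^{-\gamma}+\|T-X^P\|_n$, we get $\Delta\le2n^{-\gamma}$. Then $\|T-X^P\|_{2n}\le(2n)^{-\gamma}$. Take $P_{2n}=P_n+P$. ∎

### 6.2 Proofs of the main theorems

*Proof of Theorem 1.2.* For large $k$, (H$_n$) holds for every dyadic $n\ge m_0^{100}$. By Lemma 3.1, $P_n$ converges to some $P_\infty$ with $\alpha>0$, and $|P_n-P_\infty|_n\le Cn^{-\gamma}$. The limit $P_\infty$ determines the four constants in the theorem. By Lemma 3.1, (4.3) holds with $\mathcal L^{P_\infty}$ as the comparison landscape and with error $W^Cn^{-\gamma/2}$.

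Times that are not multiples of $q$ are handled by monotonicity of $G$: move both endpoints inward or outward along the diagonal by at most $q$. Narrow wedge data then give the Tracy–Widom rate. Proposition 3.2 bounds the normalized passage time by a power of $\log n$ w.o.p. Together with the rate, this gives convergence of the variance.

Next, fix one starting point and finitely many endpoints, at times $t_1<t_2<\cdots$. Assume that the time gaps are at least $n/W^C$. To compare joint distribution functions, replace $T$ by the landscape on each interval $[t_{j-1},t_j]$ in turn. Given the noise outside that interval, the later constraints form final data at time $t_j$, and the earlier ones form a fixed indicator. So Lemma 4.2 and Proposition 2.2(1) show that the joint distribution functions differ by at most $n^{-c}$. The same holds for a common endpoint.

The rerouting argument in Lemma 3.3 also applies to changes of time. Moving an endpoint by at most $u$ in time and $u^{2/3}$ in space changes $T$ by at most $W^3u^{1/3}$, w.o.p. With $u=n/W^{12}$, this is $o(n^{1/3})$. So, on a compact set, it suffices to prove equicontinuity on a grid with $W^C$ points.

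On this grid, the preceding comparison transfers the two-point tail bounds of $\mathcal L$ [DOV22, Section 10] to $T$, with total error $n^{-c}$. Chaining gives tightness, with continuous limits. Every subsequential limit satisfies the assumptions of (F6), and is therefore the directed landscape. ∎

*Proof of Theorem 1.1.* For exponential weights, take $p=2^{5/3}q^{2/3}$ and $\sigma=2^{4/3}q^{1/3}$, and subtract $4(t-s)+2(y-x)$ from $G$ before rescaling. As $q\to\infty$, this model converges to $\mathcal L$ [DV21, Theorem 1.7].

Its variable $U$ has an exponential tail, uniformly in $q$. This is the content of the standard bounds for passage times between boxes and for paths with large transversal fluctuation [BGZ21, Theorem 4.2 and Proposition C.8]. Paths of extreme slope are first prolonged in the diagonal direction, so that these bounds apply.

Now let $\nu_k\to\mathrm{Exp}(1)$ be laws that satisfy the moment assumption. For large $k$, we have $\mathbb Ee^{\vartheta(\omega-3/2)}\le1-c$ for a fixed $\vartheta>0$. For fixed large $q$, a union bound over paths then shows that $e^{\vartheta\sigma U}$ has mean bounded in $k$. It also shows that very long paths are uniformly irrelevant. Hence, as $k\to\infty$, the rescaled passage times and a fixed small exponential moment of $U$ converge to those of the exponential model.

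If $q_k\to\infty$ slowly enough, the models with laws $\nu_k$ satisfy the assumptions of Theorem 1.2. So no sequence of counterexamples converges to $\mathrm{Exp}(1)$. ∎

## 7 Open problems

**Problem 7.1.** Extend Theorem 1.2 to directed polymers, and deduce landscape convergence at every small fixed inverse temperature.

**Problem 7.2.** Replace the exponential moment by a moment of order above five, the threshold predicted in [BBP07].

**Problem 7.3.** Improve the rate in Theorem 1.1 to $n^{-1/3+o(1)}$, as suggested by (5.2) and (5.3).

## References

- [AKQ14] T. Alberts, K. Khanin, J. Quastel. The intermediate disorder regime for directed polymers in dimension 1+1. *Ann. Probab.*, 2014.
- [BBP07] G. Biroli, J.-P. Bouchaud, M. Potters. Extreme value problems in random matrix theory and other disordered systems. *J. Stat. Mech.*, 2007.
- [BGZ21] R. Basu, S. Ganguly, L. Zhang. Temporal correlation in last passage percolation with flat initial condition via Brownian comparison. *Comm. Math. Phys.*, 2021.
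- [Bha24] M. Bhatia. Duality in the directed landscape and its applications to fractal geometry. *IMRN*, 2024.
- [BM05] T. Bodineau, J. Martin. A universality property for last-passage percolation paths close to the axis. *Electron. Commun. Probab.*, 2005.
- [BS05] J. Baik, T. Suidan. A GUE central limit theorem and universality of directed first and last passage site percolation. *IMRN*, 2005.
- [BSS24] O. Busani, T. Seppäläinen, E. Sorensen. The stationary horizon and semi-infinite geodesics in the directed landscape. *Ann. Probab.*, 2024.
- [CH14] I. Corwin, A. Hammond. Brownian Gibbs property for Airy line ensembles. *Invent. Math.*, 2014.
- [CQR15] I. Corwin, J. Quastel, D. Remenik. Renormalization fixed point of the KPZ universality class. *J. Stat. Phys.*, 2015.
- [Dau23] D. Dauvergne. Non-uniqueness times for the maximizer of the KPZ fixed point. *Adv. Math.*
- [DOV22] D. Dauvergne, J. Ortmann, B. Virág. The directed landscape. *Acta Math.*, 2022.
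- [DV21] D. Dauvergne, B. Virág. The scaling limit of the longest increasing subsequence. Preprint, 2021.
- [DZ24] D. Dauvergne, L. Zhang. Characterization of the directed landscape from the KPZ fixed point. arXiv:2412.13032.
- [DZ26] D. Dauvergne, L. Zhang. The directed landscape in half-space. arXiv:2604.10020.
- [GH23] S. Ganguly, M. Hegde. Optimal tail exponents in general last passage percolation via bootstrapping and geodesic geometry. *Probab. Theory Related Fields*, 2023.
- [HQ18] M. Hairer, J. Quastel. A class of growth models rescaling to KPZ. *Forum Math. Pi*, 2018.
- [Joh00] K. Johansson. Shape fluctuations and random matrices. *Comm. Math. Phys.*, 2000.
- [KQ18] A. Krishnan, J. Quastel. Tracy–Widom fluctuations for perturbations of the log-gamma polymer in intermediate disorder. *Ann. Appl. Probab.*, 2018.
- [MQR21] K. Matetski, J. Quastel, D. Remenik. The KPZ fixed point. *Acta Math.*, 2021.
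- [OY01] N. O'Connell, M. Yor. Brownian analogues of Burke's theorem. *Stochastic Process. Appl.*, 2001.
- [QS23] J. Quastel, S. Sarkar. Convergence of exclusion processes and the KPZ equation to the KPZ fixed point. *J. Amer. Math. Soc.*, 2023.
- [Ran24] J. Ransford. Universality of directed polymers in the intermediate disorder regime. Preprint.
- [SSZ21] S. Sarkar, A. Sly, L. Zhang. Infinite order phase transition in the slow bond TASEP. arXiv:2109.04563.
- [SV21] S. Sarkar, B. Virág. Brownian absolute continuity of the KPZ fixed point with arbitrary initial condition. *Ann. Probab.*, 2021.
- [TS25] P. Tassopoulos, S. Sarkar. Quantitative Brownian regularity of the KPZ fixed point with arbitrary initial data. Preprint, 2025.
- [War07] J. Warren. Dyson's Brownian motions, intertwining and interlacing. *Electron. J. Probab.*, 2007.
- [Wu25] X. Wu. Applications of optimal transport to Dyson Brownian motions and beyond. Preprint.
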